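\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain} \newtheorem{Thm}{ }[section]
\newcommand{\Tan}{\operatorname{Tan}}
\newcommand{\CC}{\mathbb C}
\title{Rank two vector bundles with determinant $K(A-B)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A,B$ be generic effective divisors of degrees $a,b\ne 1$ on a generic
curve of genus $g$, and let $k\ge a+5$. We prove that the locus of stable
rank two bundles with determinant $K(A-B)$ and $k$ sections has a component
of dimension $3g-3-k(k+b-a)+\binom{k-a}{2}$ whenever this number is
non-negative. In a wide range, letting $A$ and $B$ move gives whole
components of the Brill-Noether locus with varying determinant. As a
consequence, $B^k_{2,2g-2}$ can have arbitrarily many components, of
different dimensions, on a generic curve.
\end{abstract}

\maketitle

\section{Introduction}

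Let $C$ be a smooth complex projective curve of genus $g$ with canonical
bundle $K$. Write $B^k_{2,d}$ for the scheme of stable bundles of rank two
and degree $d$ with at least $k$ independent sections, and $B^k_{2,L}$ for
the subscheme where the determinant is $L$. These schemes are determinantal.
Their components have dimension at least
$$\beta=4g-3-k(k-d+2g-2)$$
and $\beta-g$ respectively. Even on a generic curve the true dimensions can
be larger, in a way that depends on $L$.

The best known case is $L=K$. Bertram and Feinberg \cite{BF} and Mukai
\cite{Mk} found that a symmetry raises the expected dimension to
$3g-3-\binom{k+1}{2}$, which predicts bundles from $g\approx k^2/6$ onwards.
Teixidor i Bigas \cite{T1} produced a component of this dimension for
$g\ge k_1^2$ if $k=2k_1\ge 6$, and for $g\ge k_1^2+k_1+1$ if $k=2k_1+1$. She
deduced that the dimension of $B^k_{2,2g-2}$ can exceed $\beta$. Zhang
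\cite{Z} lowered her bound from about $k^2/4$ to about $11k^2/48$. Further
cases are in \cite{LNP}, and the extremal cases $(g,k)=(13,8)$ and $(16,9)$
are in \cite{FJP} and \cite{FV}.

Osserman \cite{O} showed that for any special $L$ the number $\beta-g$ must
be increased by $\binom k2$, and components of the corrected dimension are
constructed in part of the range in \cite{OT}. For generic $L$, components of
the uncorrected dimension are constructed in \cite{T3}.

We treat these situations as the ends of one family. Any line bundle can be
written as $L=K(A-B)$ with $A,B$ effective, say of degrees $a,b$. Part of the
symmetry survives when $a<k-1$, and the relevant number turns out to be
$$\rho=3g-3-k(k+b-a)+\binom{k-a}{2}.$$
We prove two results.

\begin{Thm}\label{exist}
{\bf Theorem} Let $C$ be a generic curve of genus $g$ and let $A,B$ be
generic effective divisors of degrees $a,b\ne1$. Put $L=K(A-B)$ and let
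$k\ge a+5$. If $\rho\ge0$, then $B^k_{2,L}$ is non-empty and has a
generically smooth component of dimension $\rho$.
\end{Thm}

\begin{Thm}\label{smooth}
{\bf Theorem} Let $C,A,B$ be generic, with $a,b\ge0$ arbitrary. Put
$L=K(A-B)$ and $d=\deg L$. Assume that
$$k\ge 3a+2b+5,\qquad 3g-3\ge\binom{k+b+1}{2}.$$
Then there is a bundle $E$ at which $B^k_{2,L}$ is smooth of dimension $\rho$
and $B^k_{2,d}$ is smooth of dimension $\max(\beta,\ \rho+a+b)$. If
$g\le\binom{k-a}{2}+a+b$, all bundles in the component of $B^k_{2,d}$ through
$E$ have determinant $K(A'-B')$ with $A',B'$ effective of degrees $a,b$.
\end{Thm}

\begin{Thm}\label{cor}
{\bf Corollary} Let $C$ be a generic curve of genus $g$ and let $k\ge5$.

a) If $\binom{k+1}{2}\le 3g-3$ and $g\le\binom k2$, then $B^k_{2,K}$ contains
a generically smooth component of $B^k_{2,2g-2}$, of dimension
$3g-3-\binom{k+1}{2}$.

b) If $k^2/4\le g\le 8k^2/25$, then $B^k_{2,2g-2}$ has at least
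$\lfloor k/5\rfloor$ generically smooth components whose dimensions are
pairwise different and larger than $\beta$.
\end{Thm}

The bound on $g$ in \ref{exist} and both bounds in \ref{cor} a) are necessary
for their conclusions. The case $a=b=0$ of \ref{exist} is the theorem of
\cite{T1} in the whole predicted range for $k\ge5$, and the case $a=0$ is that
of special determinants. For $a>0$ the determinant is not special, and yet the
dimension exceeds $\beta-g$. By \ref{cor} b), the number of components in rank
two can be of the order of $\sqrt g$.

We do not prove that $B^k_{2,L}$ is empty when $\rho<0$, and we do not treat
$k<a+5$. For $a=b=0$, emptiness follows from \cite{T2}, which states that
$S^2H^0(E)\to H^0(S^2E)$ is injective for every semistable $E$ of rank two and
determinant $K$ on a generic curve. Degree one cannot be allowed in
\ref{exist} without some restriction (see \ref{one}).

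Our construction joins bundles on curves of small genus along many nodes. We
then smooth the direct image of the bundle on the normalization. Each node
contributes a $2\times2$ matrix whose determinant is the smoothing parameter.
This leaves three parameters per node for the bundle, and the point is to use
all three. The local model at a node is a case of the one studied by Faltings
\cite{F}. The description of sections by Lagrangian subspaces is due to
Mumford \cite{Mu} and is used in \cite{BF}, \cite{Mk}, \cite{O}. Stability is
checked on the singular curve, as in \cite{T1}.

\section{Proof of existence}

We first fix the objects to be glued and establish the gluing procedure.

\begin{Thm}\label{pointed}
{\bf Pointed bundles} \rm
Consider $P=(C,A,B,F)$, where $A,B$ are disjoint reduced effective divisors of
degrees $a,b$, and $F$ is a rank two bundle with an isomorphism
$\wedge^2F\cong K(A+B)$. Put
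$$U=H^0(F),\quad V=H^0(F(-B)),\quad W=H^0(F(-A)),\quad Z=V\cap W,$$
and $c=\dim Z$. Serre duality gives $h^1(F)=c$, so $\dim U=a+b+c$. The bundle
$E=F(-B)$ has determinant $K(A-B)$, and $K\otimes E^*=F(-A)$. Hence
$\dim V-\dim W=a-b$.

By the residue theorem, $V/Z$ is isotropic in the symplectic space $F|_A$.
Thus $\dim V\le a+c$. We say that $P$ has {\it type} $(a,b,c)$ if equality
holds. In that case the subspace
$V\cdot W=(V\otimes W)/\wedge^2Z$ of $S^2U$ has dimension
$$N=(a+c)(b+c)-\binom c2 .$$
The traceless part of the Petri map of $E$ factors through the multiplication
$$\mu:V\cdot W\to H^0((S^2F)(-A-B))=H^0(K\otimes\operatorname{ad}E).$$
The annihilator of its image consists of the first order deformations of $E$,
with fixed determinant, to which all sections extend. We call $P$
{\it regular} if it has a type and $\mu$ is injective. We write
$\rho(P)=3g-3-N$. This is the number $\rho$ for $k=a+c$.
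\end{Thm}

\begin{Thm}\label{equations}
{\bf Lemma} Let $P$ have type $(a,b,c)$, with $C$ possibly disconnected, and
put $k=a+c$. In a deformation of $P$, the locus $h^0(F(-B))\ge k$ is locally
defined by $N$ equations, and its points near $P$ have type $(a,b,c)$.

If $C$ is connected, $P$ is regular and $F$ is stable, then $B^k_{2,L}$ is
smooth of dimension $\rho(P)$ at $E$. Moreover, near $E$ these loci form a
smooth family over the deformation space of $(C,A,B)$.
\end{Thm}

\begin{proof}
Take an effective divisor $D$ disjoint from $A+B$ with $H^1(F(D))=0$. The sum
of the residues of $v\wedge v'$ is a symplectic form on
$$H=H^0\bigl(F(D)/F(-A-B-D)\bigr),$$
and $\Lambda=H^0(F(D))$ is a Lagrangian subspace. Let $\Phi\subset H$ be given
by the local sections of $F(-B)$. Then $\Phi^\perp$ is given by those of
$F(-A)$, and $\Phi/(\Phi\cap\Phi^\perp)=F|_A$. The complex
$\Lambda\to H/\Phi$ computes the cohomology of $F(-B)$. In a family with
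parameter $u$ we can trivialize $H$, its form and $\Phi$, so that only
$\Lambda_u$ moves.

Since $V/Z$ is Lagrangian in $F|_A$, the space $V$ has an isotropic complement
$G$ in $\Phi$. Extend $G$ to a Lagrangian complement of $\Lambda$, and
identify this complement with $\Lambda^*$. The annihilator of $G$ in $\Lambda$
is $\Lambda\cap\Phi^\perp=W$, so $H/\Phi=\Lambda/V\oplus W^*$. Now $\Lambda_u$
is the graph of a symmetric form $\sigma_u$ on $\Lambda$, and the complex
reduces to $\sigma_u:V\to W^*$. Our locus is therefore the scheme
\begin{equation}\label{eqs}
\sigma_u|_{V\cdot W}=0 .
\end{equation}
At its points $\dim V_u=k$. We have $\dim Z_u\le c$ by semicontinuity and
$\dim Z_u\ge k-a$ by \ref{pointed}, so the type is unchanged.

For the last part, apply this to the relative moduli space of stable bundles
with determinant $K(A+B)$, which is smooth over the deformation space.
Regularity says that the $N$ equations have independent differentials along
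the fiber.
\end{proof}

\begin{Thm}\label{links}
{\bf Rulings and links} \rm
Let $S\subset H^0(F)$. The {\it ruling} of $S$ at $x$ is the image of $F_x^*$
in $S^*$. Generic rulings span $S^*$. By a {\it plane} we mean a two
dimensional vector space.

If $\ell,m$ are planes and $X\in\ell\otimes m$ has rank two, let $\Tan(X)$ be
the tangent space at $X$ to the level set of the determinant. Explicitly,
\begin{equation}\label{tan}
\Tan(e\otimes f-e'\otimes f')=
\langle e\otimes f',\ e'\otimes f,\ e\otimes f+e'\otimes f'\rangle .
\end{equation}
Let $\ell_i\subset S^*$ and $m_i\subset S'^*$ be planes, $i=1,\dots,n$. A
{\it link} of length $n$ on these planes consists of tensors
$X_i\in\ell_i\otimes m_i$ of rank two such that
$$\sum X_i=0,\qquad \sum\Tan(X_i)=S^*\otimes S'^* .$$
The map $\bigoplus\ell_i\otimes m_i\to S^*\otimes S'^*$ is then onto. Hence a
link deforms along with any small deformation of the planes. In particular, if
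the planes are rulings, we may move them to distinct generic points.
\end{Thm}

\begin{Thm}\label{glue}
{\bf Proposition} Let $P,P'$ be regular, and suppose that
$$V\otimes W'+W\otimes V'=S\otimes U'$$
for some $S\subset U$. Let $X_1,\dots,X_n$, $n\ge1$, be a link on rulings
$\ell_i$ of $S$ and $m_i$ of $U'$, at distinct unmarked points $x_i\in C$ and
$y_i\in C'$. For small $\epsilon\ne0$ there is a regular $P_\epsilon$, whose
type is the sum of the two types, on a curve $C_\epsilon$ of genus $g+g'+n-1$
that smooths the nodes $x_i=y_i$. It has the following properties.

a) The spaces $U_\epsilon,V_\epsilon,W_\epsilon$ tend to $U\oplus U'$,
$V\oplus V'$, $W\oplus W'$, locally uniformly away from finitely many points.

b) If $S=U$, then for each $i$ some ruling of $U_\epsilon$ tends to the graph
of an isomorphism $\theta_i:\ell_i\to m_i$. For $0\ne e\in\ell_i$, the form
$X_i$ vanishes on $\ker e\otimes\ker\theta_i(e)$.

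c) If $v_\epsilon,v'_\epsilon\in U_\epsilon$ tend to $v,v'$, the integral of
$v_\epsilon\wedge v'_\epsilon$ over the $i$-th vanishing cycle, divided by
$2\pi\sqrt{-1}\,\epsilon$, tends to
$X_i(v'(x_i),v(y_i))-X_i(v(x_i),v'(y_i))$.

d) If $F,F'$ are semistable, so is $F_\epsilon$. If in addition one of them is
stable, so is $F_\epsilon$.

Similarly, take one regular $P$, distinct unmarked points $x_1,y_1\in C$ and
any non-degenerate form $X_1$ on $F_{x_1}\otimes F_{y_1}$. Then there is a
regular $P_\epsilon$ of the same type and of genus $g+1$, satisfying a), c),
d) with $P'$ omitted.
\end{Thm}

We write $PP'$ for the result of the first operation. The second will be
called {\it adding a handle}.

\begin{proof}
In this proof $C,F,U,V,W$ refer to the disjoint union. By regularity, we can
choose covectors $\phi_j\in F_{z_j}^*$ at further distinct unmarked points
whose squares span the dual of the space $V\cdot W$ of each component. Choose
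$D$ as in \ref{equations}, away from all these points. Around the
$x_i,y_i,z_j$ take disjoint coordinate discs of radius $2$ that miss $A+B+D$.
Frame $F$ on each disc so that the wedge product is $[\ ,\ ]\,dz$, where
$[\ ,\ ]$ is the standard determinant on $\CC^2$. Write
$\phi_j=[\nu_j,\ \cdot\ ]$ and $X_i(\xi,\eta)=[M_i^0\xi,\eta]$. Let
$M^\dagger$ be the adjugate of a matrix $M$, so that
$[M\xi,\eta]=[\xi,M^\dagger\eta]$.

Let $u=(M_i,\tau_j)$ be a small collection of $2\times2$ matrices and scalars,
and put $q_i=-\det M_i$. When all $q_i\ne0$ we define a curve $C_u$ and a
bundle $F_u$ as follows. Glue the coordinates $z,w$ at $x_i,y_i$ by $zw=q_i$,
and glue local sections $\xi(z),\eta(w)$ by $\eta=w^{-1}M_i\xi$. At $z_j$,
modify the bundle by the transition matrix $1+\tau_jz^{-1}\nu_j\phi_j$, which
has determinant one. Since $[\eta,\eta']\,dw=[\xi,\xi']\,dz$, the determinant
of $F_u$ is $K(A+B)$.

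In terms of Laurent coefficients, the gluing conditions are
\begin{equation}\label{laurent}
\xi_{-r-1}=-q_i^rM_i^\dagger\eta_r,\qquad
\eta_{-r-1}=q_i^rM_i\xi_r\qquad(r\ge0),
\end{equation}
and the principal part at $z_j$ must be $\tau_j\phi_j(\xi_0)\nu_j/z$. These
conditions make sense for every small $u$.

Consider the Hilbert space of holomorphic sections of $F(D)$ outside the
closed unit discs, with $L^2$ boundary values. Let $\Pi$ send a section to the
square summable sequence of its negative Laurent coefficients. Its kernel is
$\Lambda$, and it is onto because $H^1(F(D))=0$. Fix a bounded right inverse
$J$. Our conditions read $\Pi v=\Gamma_uv$, where $\Gamma_u$ is bounded and
holomorphic in $u$, and $\Gamma_0=0$. Their solutions are
$$v_u=(1-J\Gamma_u)^{-1}v,\qquad v\in\Lambda .$$
They give a holomorphic family of subspaces $\Lambda_u\subset H$. When all
$q_i\ne0$ we have $\Lambda_u=H^0(F_u(D))$, which is Lagrangian. By continuity
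every $\Lambda_u$ is Lagrangian. So $\sigma_u$ is defined as in
\ref{equations}, and the solutions of (\ref{eqs}) with all $q_i\neq0$ have the
required type.

Apply the residue theorem to $v_u\wedge v'$ outside the discs, for
$v,v'\in\Lambda$. By (\ref{laurent}), the linear term of $\sigma_u(v,v')$ is,
up to an overall sign,
\begin{multline*}
\kappa_u(v,v')=\sum_i\bigl([M_iv(x_i),v'(y_i)]+[M_iv'(x_i),v(y_i)]\bigr)\\
+\sum_j\tau_j\phi_j(v)\phi_j(v').
\end{multline*}
Let $\mathcal Y$ be the manifold of all $u$ with $\det M_i=\det M_i^0$ for
every $i$. We claim that $\kappa:\mathcal Y\to(V\cdot W)^*$ vanishes and is
submersive at a point $u^0=(M_i^0,\tau_j^0)$. With one component, this holds
because the $\phi_j^2$ span the target. With two components, $V\cdot W$ is the
direct sum of the corresponding spaces of the components and of $S\otimes U'$.
The $\tau_j$ contribute only to the first two summands and span their duals.
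The $M_i$ contribute only to the third. So the claim, with $\tau^0=0$, is the
definition of a link.

Apply the implicit function theorem to
$\epsilon^{-1}\sigma_{\epsilon u}|_{V\cdot W}$, which is holomorphic in
$(\epsilon,u)$. We obtain a holomorphic path $u(\epsilon)\in\mathcal Y$ with
$u(0)=u^0$ along which this map vanishes and is submersive in $u$. Let
$P_\epsilon$ correspond to $\epsilon u(\epsilon)$. For fixed $\epsilon\ne0$,
the bundles $F_{\epsilon u}$ with $u\in\mathcal Y$ live on the same curve and
have the same determinant. In this family the Brill-Noether scheme is smooth
of codimension $N$ at $u(\epsilon)$. Hence $\mu$ has rank at least $N$, and
$P_\epsilon$ is regular.

The spaces in a) are the intersections of $\Lambda_{\epsilon u(\epsilon)}$
with fixed subspaces of $H$, and their dimensions are constant. This gives a).
By (\ref{laurent}), evaluation at the point $z=\epsilon$ near $x_i$ tends to
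$$v\mapsto v(x_i)-(M_i^0)^\dagger v(y_i).$$
This gives b) with $\theta_i(e)=-e\circ(M_i^0)^\dagger$, since
$X_i(\xi,\eta)=[\xi,(M_i^0)^\dagger\eta]$. The residue in c) is
$\sum_{r\in\mathbb Z}[\xi_{-r-1},\xi'_r]$, and substituting (\ref{laurent})
gives the stated limit.

For d), note that near a node $F_\epsilon$ is the cokernel of
$$\begin{pmatrix}w&\epsilon M_i^\dagger\\-\epsilon M_i&z\end{pmatrix},
\qquad M_i=M_i(\epsilon),$$
on the $(z,w)$-plane. This map of sheaves is injective for every $\epsilon$.
So the $F_\epsilon$ form a flat family, whose fiber at $0$ is the direct image
of $F$ on the nodal curve. Suppose that, for a sequence $\epsilon\to0$, the
bundle $F_\epsilon$ has a rank one subsheaf of Euler characteristic $\chi_0$.
By properness of the relative Quot space, the fiber at $0$ has a subsheaf of
Euler characteristic $\chi_0$ and of rank one on each component. This subsheaf
lies in the direct image of a line subbundle of $F$. Hence
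$\chi_0\le\chi(F)/2=\chi(F_\epsilon)/2$, strictly if $F$ is stable on one
component. Taking for $\chi_0$ the least value that would violate
(semi)stability proves d).
\end{proof}

\begin{Thm}\label{position}
{\bf Position of the rulings} \rm
A {\it triangle} in a three dimensional space consists of three planes with
zero intersection. Its sides are $\langle e_{i+1},e_{i+2}\rangle$, with
indices modulo $3$, for a basis $e_1,e_2,e_3$ whose elements we call vertices.
Fix a three dimensional space $Q$ and a triangle $\Delta$ in $Q^*$.

Let $S$ be a space of sections of dimension $s$ on a connected curve. We say
that $S$ is

{\it free} if it has $\lfloor s/2\rfloor$ rulings that are planes in direct
sum;

{\it triangular} if $s=2r+3$ and it has $r$ rulings that are planes in direct
sum, modulo which three further rulings form a triangle;

{\it linkable} if there is a link of length $s$ on rulings of $S$ and sides of
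$\Delta$, with repetitions allowed.

These are open conditions on the rulings. A triangular space is free.
\end{Thm}

\begin{Thm}\label{triangle}
{\bf Lemma} A triangular space $S$ is linkable. If $\dim S'=2$, there is also
a link of length $\dim S$ on rulings of $S$ and the planes $m_i=S'^*$, whose
only linear relation is $\sum X_i=0$.
\end{Thm}

\begin{proof}
In the first case put $S'=Q$ and let $f_1,f_2,f_3$ be the vertices of
$\Delta$. In the second let them be generic in $S'^*$. If $\dim S=3$ and the
$e_i$ are the vertices of a triangle of rulings, take
\begin{equation}\label{basic}
X_i=e_{i+1}\otimes f_{i+1}-e_{i+2}\otimes f_{i+2},\qquad i=1,2,3 .
\end{equation}
Their sum is zero, and this is their only relation. By (\ref{tan}), the spaces
$\Tan(X_i)$ together contain all $e_j\otimes f_l$ with $j\ne l$, and the
pairwise sums of the $e_j\otimes f_j$. So (\ref{basic}) is a link.

In general, let $\pi_1,\dots,\pi_r$ and $\ell_1,\ell_2,\ell_3$ be rulings as
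in the definition, taken at generic points. The $r+2$ rulings
$\pi_1,\dots,\pi_r,\ell_1,\ell_2$ span $S^*$. As the curve is irreducible, any
$r+2$ of our generic rulings span $S^*$.

Form (\ref{basic}) in $S^*/\bigoplus\pi_h$ and lift each $X_i$ to $\ell_i$.
Then
$$X_1+X_2+X_3=\sum_jd_j\otimes f_j=\sum_hY_h,\qquad Y_h\in\pi_h\otimes S'^*,$$
where $d_j\in\bigoplus\pi_h$ is the difference of the two lifts of $e_j$. The
rulings other than $\pi_h$ span $S^*$, so the components of $d_1,d_2,d_3$ in
$\pi_h$ span $\pi_h$. It now suffices to find, for each $h$, rank two tensors
$X'_h,X''_h$ on the ruling $\pi_h$ and on allowed planes of $S'^*$, with
$$X'_h+X''_h=-Y_h,\qquad \Tan(X'_h)+\Tan(X''_h)=\pi_h\otimes S'^* .$$

If $\dim S'=2$, then $Y_h\ne0$. For generic $X'_h$, the two tensors have rank
two and are not proportional. Their tangent spaces are then different
hyperplanes, as required. In a relation among all the tensors, the
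coefficients of $X_1,X_2,X_3$ are equal. After subtracting a multiple of the
sum, the remaining coefficients vanish because the $X'_h,X''_h$ are
independent.

If $S'=Q$, then $Y_h$ has rank two and lies in $\pi_h\otimes m$ for a plane
$m$. Choose a vertex $w_1$ of $\Delta$ outside $m$. The two sides through
$w_1$ meet $m$ in a basis $w_2,w_3$ of $m$. Write
$Y_h=u_2\otimes w_2-u_3\otimes w_3$, put $u_1=u_2+u_3$ and take
\begin{equation}\label{extra}
X'_h=u_3\otimes w_3-u_1\otimes w_1,\qquad
X''_h=u_1\otimes w_1-u_2\otimes w_2 .
\end{equation}
By (\ref{tan}), the sum of the tangent spaces contains $u_3\otimes w_1$ and
$u_2\otimes w_1$, hence $\pi_h\otimes w_1$. It then contains
$u_1\otimes w_j$ and $u_j\otimes w_j$ for $j=2,3$, hence everything.
\end{proof}

\begin{Thm}\label{rules}
{\bf Lemma} In \ref{glue}, let $S_\epsilon$ be one of
$U_\epsilon,V_\epsilon,W_\epsilon$. Write its limit as $S_1\oplus S_2$, with
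the two summands in either order.

a) If $S_1$ is free of even dimension (possibly zero) and $S_2$ is free or
triangular, then $S_\epsilon$ is respectively free or triangular.

b) If $S_1$ is free of odd dimension and $S_2$ is triangular, then
$S_\epsilon$ is free.

c) If $S_1$ is linkable or zero and $S_2$ is linkable, then $S_\epsilon$ is
linkable.
\end{Thm}

\begin{proof}
For a) and c), take the union of the rulings or links of the two summands and
use openness.

For b), divide $S_\epsilon^*$ by rulings close to $(\dim S_1-1)/2$ independent
rulings of $S_1$ and to the $r$ rulings of $S_2$ in \ref{position}. The
quotient has dimension four. Generic rulings give an irreducible family of
lines that spans $\mathbb P^3$. Because of the triangle, these lines have no
common point. Lines that meet pairwise are coplanar or concurrent, so two of
our lines are disjoint. Hence $S_\epsilon$ is free.
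\end{proof}

\begin{Thm}\label{hecke}
{\bf Lemma} Let $(C,0,0,F_0)$ be regular of type $(0,0,s)$, with $F_0$ stable
and $C$ non-hyperelliptic of genus at least three. Take generic covectors
$\lambda_j\in (F_0)^*_{p_j}$ at $t\le s$ generic points, and split
$\sum p_j=A+B$. Let $G\subset F_0$ be the kernel of all the $\lambda_j$, and
put $F=G(A+B)$. Then $F$ is stable and $(C,A,B,F)$ is regular of type
$(a,b,s-t)$, with $U=H^0(F_0)$ and $Z=\bigcap\ker\lambda_j$.
\end{Thm}

\begin{proof}
The $\lambda_j$ are independent on $H^0(F_0)$, so $Z=H^0(G)$ has dimension
$s-t$. Then $\dim U=s$, and $F_0\subset F$ gives $U=H^0(F_0)$. The subspace
$V$ is cut out by the $b$ covectors at $B$, which gives the type. The map
$\mu$ is a restriction of the one for $F_0$, so it is injective.

For stability, impose the covectors one at a time. If $G'$ is stable, its
modification can only be destabilized by a line subbundle $M\subset G'$ with
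$2\deg M=\deg G'-1$ whose fiber is killed by the covector. It is enough to
show that there are finitely many such $M$. Two of them satisfy
$M_i\otimes M_j=\det G'(-x_{ij})$ for a point $x_{ij}$. They are not
isomorphic, since otherwise a combination of the two inclusions would vanish
at $x_{ij}$ and destabilize $G'$. Four of them would give
$x_{12}+x_{34}\sim x_{13}+x_{24}$. These divisors are then equal, so
$M_2\cong M_3$ or $M_1\cong M_4$, a contradiction.
\end{proof}

{\bf Examples} The construction uses the following regular pointed bundles.

For $i=0,2,3$, take $B=0$, $\deg A=i$ and $(C,A)$ generic of genus $3,2,1$
respectively. Then $K(A)$ is generated by its three sections. Let $F$ be the
dual of the kernel of $H^0(K(A))\otimes\mathcal O\to K(A)$ (for $i=0$, this is
the bundle of \cite{PR} that appears in \cite{T1}). For $i=0,3$ it is an
extension of $K(A-x)$ by $\mathcal O(x)$, for any point $x$. For $i=2$ it is
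an extension of $K$ by $\mathcal O(A)$. In all cases this gives
$U=H^0(K(A))^*$.

Three non-collinear points of the plane model give a triangle of rulings. No
conic contains a triangle, so $\mu$ is injective. A quotient line bundle of
$F$ is generated and non-trivial, so its degree is at least the gonality.
Hence $F$ is stable for $i=0,3$ and semistable for $i=2$. Call these pointed
bundles $T_0,T_2,T_3$. Let $T_1$ be obtained from $T_0$ by \ref{hecke} with
$a=1$, $b=0$.

Thus $T_i$ has type $(i,0,3-i)$. Its space $U=V$ is triangular, and its space
$W$ is free because the rulings of $U$ have no common vector. We have
$\rho(T_i)=\delta_i$, where $\delta_1=1$ and $\delta_i=0$ otherwise. Let
$T'_i$ be obtained by exchanging $A$ and $B$.

Finally, let $R_a,R_b,R_c$ be the bundle $\mathcal O^2$ on $\mathbb P^1$ with
$\deg A=2$, on $\mathbb P^1$ with $\deg B=2$, and on an unmarked elliptic
curve. They are regular and semistable, of types $(2,0,0)$, $(0,2,0)$,
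$(0,0,2)$, and have $\rho=-3$.

\begin{proof}[Proof of \ref{exist}]
Put $c=k-a\ge5$. It suffices to construct a regular stable $P$ of type
$(a,b,c)$ with $0\le\rho(P)\le2$. Its genus is then the least one with
$\rho\ge0$. Adding handles gives all larger genera, and \ref{equations} passes
to the generic $(C,A,B)$.

When we attach one of the examples $P'$ to some $P$, the space
$V\otimes W'+W\otimes V'$ equals $S\otimes U'$ with
$$S=U\ \text{ for }T_0,R_c;\qquad S=W\ \text{ for }T_3,R_a;\qquad
S=V\ \text{ for }T'_3,R_b .$$
If $P$ has $B=0$, this also holds with $S=U$ for every $T'_j$. For a link of
length $n$,
$$\rho(PP')=\rho(P)+\rho(P')+3n-\dim S\cdot\dim U' .$$
We always use $n=\dim S$. So $T_j$ or $T'_j$ can be attached when $S$ is
linkable, and this raises $\rho$ by $\delta_j$. By \ref{triangle}, any of
$R_a,R_b,R_c$ can be attached when $S$ is triangular, and this raises $\rho$
by $\dim S-3$.

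Let $i,j,l\in\{0,1,2\}$ be the residues of $a$, $b$, $a+b+c$ modulo $3$. After
exchanging $A$ and $B$ if necessary, we are in one of the rows below. Start
from the pointed bundle in the second column, glued from left to right. The
last two columns list the dimensions of the non-zero summands from which $V$
and $W$ are built. Summands of dimension three are triangular, and the others
are free.
$$\begin{array}{l|l|c|c|c|c}
 & &\text{type}&\rho&V&W\\ \hline
l=0&T_iT'_j&(i,j,6-i-j)&\delta_i+\delta_j&3,\,3-j&3-i,\,3\\
l=2,\ j=2&T_iR_b&(i,2,3-i)&\delta_i&3&3-i,\,2\\
l=2,\ i\le1,\ j=0&T_iR_c&(i,0,5-i)&\delta_i&3,2&3-i,\,2\\
l=2,\ i=j=1&T_1R_cT'_1&(1,1,6)&2&3,2,2&2,2,3\\
l=1,\ j=1&T_iR_bR_b&(i,4,3-i)&\delta_i&3&3-i,\,2,2\\
l=1,\ i=j=0&T_0R_cR_c&(0,0,7)&2&3,2,2&3,2,2\\
l=1,\ i=0,\ j=2&T_0R_cR_b&(0,2,5)&2&3,2&3,2,2\\
l=1,\ i=j=2&T_0R_aR_b&(2,2,3)&2&3,2&3,2
\end{array}$$
By \ref{rules} a), every gluing in the table uses a triangular $S$ of
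dimension $3$ or $5$. By \ref{triangle} and \ref{rules}, the resulting $U$ is
linkable.

Let $(a_0,b_0,c_0)$ be the type in the table. It is congruent to $(a,b,c)$
modulo $3$. We have $a_0\le a$ and $b_0\le b$ because $a,b\ne1$, and $c_0\le c$
because $c_0\le7$ and $c\ge5$. Attach $(c-c_0)/3$ copies of $T_0$. This is
possible because $U$ stays linkable.

We claim that $V$ and $W$ are now linkable. By \ref{rules} and \ref{triangle},
each entry in the last two columns is of one of three kinds.

\begin{itemize}
\item It is $3$, or $3,3$, or a single $3$ together with some $2$'s. The space
is linkable and remains so.
\item It is $3,1$ or $1,3$, or consists of $2$'s. The space is free of even
dimension. Here $c_0\le4$, so at least one $T_0$ was attached. The first one
makes the space triangular.
\item It is $1,2$ or $1,2,2$. The space is free of odd dimension. Here
$c_0=1$, so at least two copies of $T_0$ were attached. The first makes the
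space free of even dimension, and the second makes it triangular.
\end{itemize}
This proves the claim.

Now attach $(a-a_0)/3$ copies of $T_3$ and $(b-b_0)/3$ copies of $T'_3$. Both
$V$ and $W$ stay linkable throughout. We reach type $(a,b,c)$, and $\rho$ still
has the value in the table, which is $0$, $1$ or $2$.

All the pieces are semistable. Since $c\ge5$, one of the stable pieces
$T_0,T_1,T'_1$ occurs. So the result is stable by \ref{glue} d).
\end{proof}

\begin{Thm}\label{one}
{\bf Remark} For $g=10$, $a=0$, $b=1$, $k=6$ we have $\rho=0$, but
$B^k_{2,L}$ is empty on a generic curve.
\end{Thm}

\begin{proof}
Let $E$ be in this locus, with $B=p$. Then $h^0(E(p))=h^0(E)+1\ge7$. So the
sections of $E(p)$ lie in a bundle $E_0$ of determinant $K$ with
$E\subset E_0\subset E(p)$. This bundle is semistable. It is not stable, by
the theorem of \cite{T2} and because $28>27$. But then $C$ has a line bundle
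of degree $9$ with four sections, against the Brill-Noether theorem.
\end{proof}

\section{Proof of smoothness}

For a regular $P$, the kernel of the traceless part of the Petri map is
$\wedge^2Z$. On this kernel the trace part is the wedge product
$$\wedge^2Z\to H^0(K(-A-B))\subset H^0(K).$$
We shall show that it can have maximal rank, working with $A=B=0$ and applying
\ref{hecke} at the end.

Suppose that $A=B=0$ in \ref{glue}, and that subspaces
$\hat Z_\epsilon\subset U_\epsilon$ tend to $\hat Z$. Consider the map
$$\Theta:\wedge^2\hat Z\to H^0(K_C)\oplus H^0(K_{C'})\oplus\CC^n$$
given by the wedge products on the components and by the $n$ expressions in
\ref{glue} c). For a handle, the middle summand is omitted. By \ref{glue} a)
and c), $\Theta$ is a limit of linear maps that factor through
$H^0(K_{C_\epsilon})$. Therefore, for small $\epsilon$,
\begin{equation}\label{rank}
\operatorname{rank}\bigl(\wedge^2\hat Z_\epsilon\to H^0(K_{C_\epsilon})\bigr)
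\ge\operatorname{rank}\Theta .
\end{equation}

\begin{Thm}\label{conditions}
{\bf Two conditions} \rm
Let $P$ be regular of type $(0,0,s)$. Take generic covectors
$\lambda_1,\dots,\lambda_t$ of $F$ at generic points $p_1,\dots,p_t$, and put
$Z_t=\bigcap\ker\lambda_j\subset U$. We consider the following conditions.

\smallskip
$(H_t)$ The map $\wedge^2Z_t\to H^0(K)$ has rank $g-t$. In other words, its
image is $H^0(K(-\sum p_j))$.

\smallskip
$(L_t)$ There is a link $X_1,\dots,X_s$ on rulings $\ell_i$ of $U$ and sides
$m_i$ of $\Delta$, and there are $e\in\ell_1$ and $f\in m_1$, such that:
$e|_{Z_t}\ne0$; $f$ is not a multiple of a vertex; $X_1$ vanishes on
$\ker e\otimes\ker f$; and the restrictions of the $X_i$ to
$(Z_t\cap\ker e)\otimes\ker f$ span a space of dimension $s-2$.

\smallskip
The last requirement says that $X_1=0$ and $\sum X_i=0$ generate the relations
among the restrictions. The line spanned by $f$ is determined by $X_1$ and
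$e$, and varies continuously with them. So $(L_t)$ persists under small
deformations. By semicontinuity and irreducibility, it suffices in each
condition to prove the lower bound on the rank for one choice of independent
covectors.
\end{Thm}

\begin{Thm}\label{start}
{\bf Lemma} The pointed bundles $T_0$, $T_0R_c$, $T_0R_cR_c$ satisfy $(H_0)$
and $(L_0)$.
\end{Thm}

\begin{proof}
For $T_0$ and $R_c$ the map $\wedge^2U\to H^0(K)$ is an isomorphism. When
$R_c$ is attached by the link of \ref{triangle}, the map $\Theta$ is the
direct sum of the two wedge products and of a map $U\otimes U'\to\CC^n$ of
rank $n-1$. So $(H_0)$ follows from (\ref{rank}).

In the three cases $U$ is triangular. For $(L_0)$, take the link made of the
lifts of (\ref{basic}) and the tensors (\ref{extra}), with $e\in\ell_1$
generic. Then $f$ is generic in $m_1$. Consider a relation among the
restrictions to $\ker e\otimes\ker f$. Modulo $\bigoplus\pi_h$ we have $X_1=0$
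and $X_2=-X_3\ne0$. So, after subtracting the two known relations, we may
assume that $X_1,X_2,X_3$ do not occur.

The $\pi_h$ are independent modulo $e$. Hence for each $h$ we are left with
$\gamma'X'_h+\gamma''X''_h=0$ in $\pi_h\otimes(Q^*/f)$. By (\ref{extra}), both
$$\gamma'w_3+(\gamma''-\gamma')w_1\quad\text{and}\quad
-\gamma''w_2+(\gamma''-\gamma')w_1$$
are multiples of $f$. They lie on different sides of $\Delta$, and $f$ lies on
only one side. So one of them is zero, which forces $\gamma'=\gamma''=0$.
\end{proof}

\begin{Thm}\label{step}
{\bf Lemma} If $P$ satisfies $(H_t)$ and $(L_t)$, and $s>2t$, then $T_0$ can
be attached by a link of length $s$ so that $PT_0$ satisfies $(H_{t+1})$ and
$(L_{t+1})$.
\end{Thm}

\begin{proof}
Identify $Q$ with the space $U'$ of $T_0$ so that the sides of $\Delta$ are
rulings. Move the link of $(L_t)$ slightly, so that its points are distinct,
and use it in \ref{glue}. The new genus is $g_1=g+s+2$.

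To prove $(H_{t+1})$, keep $\lambda_1,\dots,\lambda_t$ on $C$. By \ref{glue}
b), after rescaling $f$ we can choose $\lambda_{t+1}$ tending to
$e+f\in U^*\oplus U'^*$. Then $\hat Z$ is the kernel of $e+f$ in
$Z_t\oplus U'$. The map $\Theta$ takes values in
$$H^0(K_C(-\textstyle\sum p_j))\oplus H^0(K_{C'})\oplus\CC^s_0,$$
where $\CC^s_0$ is the hyperplane of vectors with sum zero. This space has
dimension $g_1-t$. We must show that the annihilator of the image has
dimension at most one.

Let $(\omega,\omega',\gamma)$ be in the annihilator, where $\gamma\in\CC^s$ is
taken modulo constants. The space $\hat Z$ contains both $Z_t\cap\ker e$ and
$\ker f$, so $\sum\gamma_iX_i$ vanishes on their tensor product. By $(L_t)$,
$\gamma$ is a multiple of $(1,0,\dots,0)$. It remains to see that $\gamma=0$
implies $\omega=\omega'=0$.

If $\gamma=0$, the skew form induced by $\omega\oplus\omega'$ on
$Z_t\oplus U'$ vanishes on $\hat Z$. So it equals $(e+f)\wedge(e'+f')$ for
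some $e'\in Z_t^*$ and $f'\in U'^*$. Its mixed part $e\wedge f'-e'\wedge f$ is
zero. Hence $e'+f'$ is a multiple of $e+f$, and the form is zero. By $(H_t)$
for $P$ and $(H_0)$ for $T_0$, we get $\omega=\omega'=0$. Now (\ref{rank})
gives $(H_{t+1})$.

To prove $(L_{t+1})$, it suffices to work in the limit $U\oplus U'$, with the
limit rulings provided by \ref{glue} a) and b). We use a second copy of $Q$,
and a second copy $X_1,\dots,X_s,e,f$ of the data of $(L_t)$. This time we
take $\lambda_{t+1}$ generic on $C'$.

Choose a node $i$ of the gluing, with planes $\ell_i\subset U^*$ and
$m_i\subset U'^*$. Choose a triangle of rulings of $U'$ having $m_i$ as a
side. Let $X'_1,X'_2,X'_3$ be the link (\ref{basic}) between this triangle and
$\Delta$, relabelled so that $X'_1$ lies on $m_i$. Lift $X'_1$ to the graph of
$\theta_i$. The lift is $X'_1+Y$ with $Y\in\ell_i\otimes Q^*$.

As we renumber and rescale the vertices of the triangle, the possible $Y$ span
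$\ell_i\otimes Q^*$. As $i$ varies too, they span $U^*\otimes Q^*$. The space
$(Z_t\cap\ker e)\otimes\ker f$ has dimension $2(s-t-1)>s-2$. So we can arrange
that the restriction of $Y$ to it is not in the span of the restrictions of
$X_1,\dots,X_s$.

Write $-Y=\dot X_1+\dots+\dot X_s$, with each $\dot X_j$ on the same planes as
$X_j$. For small $\delta\ne0$, the $s+3$ tensors
$$X_j+\delta\dot X_j\ \ (1\le j\le s),\qquad
\delta(X'_1+Y),\qquad\delta X'_2,\qquad\delta X'_3$$
have sum zero. They form a link, because the tangent spaces of the first $s$
span $U^*\otimes Q^*$ and those of the last three span the quotient. Their
linear span contains
$$X_j+\delta\dot X_j\ \ (2\le j\le s-1),\qquad Y,\qquad X'_2,\qquad X'_3 .$$
It is enough to check that, for $\delta=0$, these $s+1$ tensors are
independent on
$$\bigl((Z_t\cap\ker e)\oplus\ker\lambda_{t+1}\bigr)\otimes\ker f .$$
The first $s-1$ are supported on the first summand, where they are independent
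by $(L_t)$ and the choice of $Y$. The last two are supported on the second
summand. There the vertices $e_j$ in (\ref{basic}) restrict to pairwise
independent vectors. The $f_j$ restrict to non-zero vectors that are not all
proportional. So the three tensors $e_j\otimes f_j$ stay independent, and
hence so do $X'_2$ and $X'_3$.
\end{proof}

\begin{proof}[Proof of \ref{smooth}]
Put $t=a+b$, $c=k-a$ and $s=k+b=c+t$. The hypotheses say that $s\ge3t+5$ and
$3g-3\ge\binom{s+1}{2}$. In particular $g>s$. Write $s=s_0+3m$ with
$s_0\in\{3,5,7\}$. Then $m\ge t$.

Start from the pointed bundle of type $(0,0,s_0)$ in \ref{start} and apply
\ref{step} $m$ times. We obtain a regular stable $P$ of type $(0,0,s)$ with
$\rho(P)\le2$ that satisfies $(H_m)$. It also satisfies $(H_t)$. Indeed, if
$(H_{j+1})$ holds, the image of $\wedge^2Z_j$ contains
$H^0(K(-p_1-\dots-p_j-p))$ for generic $p$. These hyperplanes span
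$H^0(K(-p_1-\dots-p_j))$, so $(H_j)$ holds.

The genus of $P$ is the least one allowed by the hypotheses. Add handles until
the genus is $g$. A non-zero element of the kernel of $\wedge^2Z_t\to H^0(K)$
is a non-zero section of $F\boxtimes F$ on $C\times C$. For generic
$x_1,y_1,X_1$ it is therefore not killed by the last coordinate of $\Theta$.
By (\ref{rank}), each handle raises the rank by one until the map is
injective, and it then stays injective. So the rank in genus $g$ is
$\min\bigl(\binom c2,\ g-t\bigr)$. By \ref{equations} and semicontinuity, we
may assume that $C$ is generic.

Now \ref{hecke} gives a regular stable pointed bundle of type $(a,b,c)$, with
$A,B$ generic and $Z=Z_t$. Let $E=F(-B)$. By \ref{equations}, $B^k_{2,L}$ is
smooth of dimension $\rho$ at $E$. The full Petri map of $E$ has rank
$N+\min\bigl(\binom c2,\ g-t\bigr)$. So the tangent space to $B^k_{2,d}$ at
$E$ has dimension
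$$4g-3-N-\min\Bigl(\binom c2,\ g-t\Bigr)=\max(\beta,\ \rho+a+b).$$

The dimension of $B^k_{2,d}$ at $E$ is at least $\beta$. By \ref{equations},
moving $A$ and $B$ gives a family of dimension $\rho+a+b$ through $E$. The map
$(A,B)\mapsto K(A-B)$ is an immersion at our point, since
$h^0(K(-A-B))=g-t$. So this family locally injects into $B^k_{2,d}$. Hence the
dimension at $E$ equals that of the tangent space, and $B^k_{2,d}$ is smooth
at $E$.

Finally, $g\le\binom c2+a+b$ is equivalent to $\rho+a+b\ge\beta$. In that case
the family just described is Zariski dense in the component through $E$, which
proves the statement about determinants.
\end{proof}

\begin{proof}[Proof of \ref{cor}]
Part a) is \ref{smooth} with $a=b=0$.

For b), take any integer $a=b$ with $0\le a\le k/5-1$. Then $k\ge3a+2b+5$, and
$$\binom{k+a+1}{2}\le\frac{18k^2}{25}-\frac{3k}{5}\le 3g-3,\qquad
\binom{k-a}{2}>\frac{8k^2}{25}\ge g .$$
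So \ref{smooth} gives a generically smooth component of $B^k_{2,2g-2}$ of
dimension
$$\beta+\binom{k-a}{2}+2a-g>\beta .$$
This number drops by $k-a-3>0$ when $a$ increases by one. Hence the
$\lfloor k/5\rfloor$ values of $a$ give components of different dimensions.
\end{proof}

\begin{thebibliography}{LNP}

\bibitem[BF]{BF} A. Bertram, B. Feinberg, {\it On stable rank two bundles with
canonical determinant and many sections}, Algebraic Geometry (Catania
1993/Barcelona 1994), Lecture Notes in Pure and Appl. Math. 200 (1998),
259--269.

\bibitem[F]{F} G. Faltings, {\it Moduli-stacks for bundles on semistable
curves}, Math. Ann. 304 (1996), 489--515.

\bibitem[FJP]{FJP} G. Farkas, D. Jensen, S. Payne, {\it The non-abelian
Brill-Noether divisor on $\overline{\mathcal M}_{13}$ and the Kodaira
dimension of $\overline{\mathcal R}_{13}$}, arXiv:2110.09553.

\bibitem[FV]{FV} G. Farkas, A. Verra, {\it The moduli space of curves of genus
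16 is uniruled}, arXiv:2610.12364.

\bibitem[LNP]{LNP} H. Lange, P. E. Newstead, S. S. Park, {\it Non-emptiness of
Brill-Noether loci in $M(2,K)$}, arXiv:1311.5007.

\bibitem[Mk]{Mk} S. Mukai, {\it Vector bundles and Brill-Noether theory}, MSRI
Publications 28 (1995), 145--158.

\bibitem[Mu]{Mu} D. Mumford, {\it Theta characteristics of an algebraic
curve}, Ann. Sci. \'Ecole Norm. Sup. 4 (1971), 181--192.

\bibitem[O]{O} B. Osserman, {\it Brill-Noether loci with fixed determinant in
rank 2}, arXiv:1005.0448.

\bibitem[OT]{OT} B. Osserman, M. Teixidor i Bigas, {\it Linked symplectic
forms and limit linear series in rank 2 with special determinant},
arXiv:1405.3314.

\bibitem[PR]{PR} K. Paranjape, S. Ramanan, {\it On the canonical ring of a
curve}, Algebraic Geometry and Commutative Algebra II, Kinokuniya (1988),
503--516.

\bibitem[T1]{T1} M. Teixidor i Bigas, {\it Rank two vector bundles with
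canonical determinant}, Math. Nachr. 265 (2004), 100--106.

\bibitem[T2]{T2} M. Teixidor i Bigas, {\it Petri map for rank two bundles with
canonical determinant}, Compositio Math. 144 (2008), 705--720.

\bibitem[T3]{T3} M. Teixidor i Bigas, {\it Existence of vector bundles of rank
two with fixed determinant and sections}, arXiv:1007.2308.

\bibitem[Z]{Z} N. Zhang, {\it Towards the Bertram-Feinberg-Mukai conjecture},
arXiv:1409.0971.

\end{thebibliography}

\end{document}
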